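\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\da}{\dashrightarrow}
\newcommand{\rra}{\rightrightarrows}
\newcommand{\on}{\operatorname}
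\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cl}{\wt{\mathbb{C}\mathrm{l}}}

\begin{document}

\title{Dirac structures of compact type and group-valued moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasi-symplectic groupoid determines a Dirac structure on its base, and a theory of moment maps with values in that base. We classify all proper quasi-symplectic groupoids up to Morita equivalence. The invariants are an integral affine orbifold with a root attached to each wall, and a cohomology class of degree two. If the orbifold is compact, we prove that it is finitely covered by a product of alcoves of affine Kac-Moody algebras with a closed affine orbifold. It follows that twisted group-valued moment maps are the only theory of compact type with a simply connected target. As applications, we show that a Dirac structure of compact type is regular if and only if its Dixmier-Douady class is torsion, and we prove a convexity theorem for moment maps with arbitrary monodromy.
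\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Compact connected Lie groups $K$ are classified by their root data: a lattice, together with a chamber whose walls carry roots and coroots. The chamber has a symplectic meaning. It is the orbit space of the symplectic groupoid $T^*K\rra\kk^*$, whose actions are the Hamiltonian $K$-spaces. In the same way, the alcove of a simply connected group $G$ is the orbit space of the groupoid $G\times G\rra G$, whose actions are the spaces with $G$-valued moment maps of \cite{AMM}.

Both are examples of \emph{quasi-symplectic groupoids} $\G\rra X$ \cite{BCWZ,Xu}. Any such groupoid defines a Dirac structure $E\subset TX\oplus T^*X$ and a notion of Hamiltonian space with $X$-valued moment map. Xu \cite{Xu} showed that Morita equivalent groupoids have equivalent categories of Hamiltonian spaces. A Morita class may therefore be regarded as a \emph{moment map theory}, with \emph{proper} groupoids playing the role of compact groups.

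Several constructions are available in this generality. In particular, Alekseev and Meinrenken \cite{AM} attached a Dixmier-Douady bundle $\A_E$ to every Dirac structure, and their functor gives every Hamiltonian space a twisted $\on{Spin}_c$-structure with values in $\A_E$. Their applications concern the targets $\kk^*$ and $G$. One would like to know which other theories there are, and what $\A_E$ says about them.

Our first result is a classification of all proper theories. The orbit space of a proper quasi-symplectic groupoid is an orbifold with corners $\B$, modeled on chambers with their lattices and roots. We call this a \emph{root orbifold}. It carries an explicit sheaf of abelian groups $\ZZ$, and Theorem \ref{th:class} gives a bijection
\[
\left\{\begin{array}{c}\text{proper quasi-symplectic groupoids}\\ \text{up to Morita equivalence}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{pairs }(\B,c),\ c\in H^2(\B,\ZZ),\\ \text{up to isomorphism}\end{array}\right\}.
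\]
No regularity or connectedness is assumed.

There are many non-compact root orbifolds; every generalized Cartan matrix gives one. The compact ones turn out to be very restricted. Theorem \ref{th:split} says that a compact connected root orbifold has a finite cover of the form
\begin{equation}\label{eq:intro}
\Delta_1\times\cdots\times\Delta_m\times\B_0,
\end{equation}
where the $\Delta_s$ are alcoves of affine Kac-Moody algebras and $\B_0$ is an integral affine orbifold without boundary. This is parallel to the decomposition of a compact Lie group into simple factors and a torus. We assume neither that the affine structure is complete, nor anything about its monodromy.

The two theorems together characterize group-valued moment maps (Theorem \ref{th:sc}):
\begin{quote}
\emph{Every compact, source connected quasi-symplectic groupoid over a simply connected manifold is Morita equivalent to the groupoid of twisted conjugation $(G/Z)\ltimes G\kappa$.}
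\end{quote}
Here $G$ is compact and simply connected, $\kappa$ is a diagram automorphism, and $Z$ is a central subgroup fixed by $\kappa$.

The decomposition \eqref{eq:intro} also explains the role of the bundle $\A_E$. For the Dirac structure of any compact quasi-symplectic groupoid over a connected base, Theorem \ref{th:dd} states that
\[ E\text{ is regular}\quad\Longleftrightarrow\quad \on{DD}(\A_E)\text{ is torsion},\]
and that the background 3-form of a non-regular $E$ is never exact. Crainic, Fernandes and Mart\'inez Torres \cite[Theorem 6]{CFM2} recently proved that Poisson manifolds of compact type are regular. Since $\A_E$ is Morita trivial for Poisson structures, we obtain a new proof of their result, and extend it to twisted Poisson structures and to untwisted Dirac structures. A second application is a global convexity theorem for compact Hamiltonian spaces of arbitrary proper quasi-symplectic groupoids (Theorem \ref{th:convex}).

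We build on earlier work in several places. The local normal form, the affine structure on the orbit space, and convexity theorems under additional hypotheses are due to Zung \cite{Zu}. The orbifold structure and the Weyl group of the orbit space were studied in \cite{CFM2}. For regular groupoids, the classification by a degree two class is the theory of symplectic gerbes in \cite{CFM1}. Our use of local root data and of a sheaf of automorphisms follows Knop's classification of multiplicity free manifolds \cite{Kn2}. The proof of \eqref{eq:intro} uses a local-to-global argument in the spirit of \cite{CDM}, with integrality taking the place of properness, and ideas of Koszul, Vey \cite{Ve} and Vinberg \cite{Vi} on convex domains. We do not classify the closed affine orbifolds $\B_0$, and we do not decide which pairs $(\B,c)$ with compact $\B$ are represented by a compact groupoid.

Section \ref{sec:groupoids} recalls the definitions and describes the local models. Root orbifolds are introduced in Section \ref{sec:root}, and the classification is proved in Section \ref{sec:class}. Section \ref{sec:poly} contains the affine geometry, which is applied to compact orbit spaces in Section \ref{sec:compact}. Sections \ref{sec:dd} and \ref{sec:ham} treat the Dixmier-Douady class and the convexity theorem.

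\section{Quasi-symplectic groupoids}\label{sec:groupoids}
All manifolds, including those of arrows, are Hausdorff and second countable.

\subsection{Dirac morphisms}
We use the terminology of \cite[Section 2]{AM}. For a vector bundle $V$ put $\VV=V\oplus V^*$, and write $\T X=TX\oplus T^*X$. A bundle map $\Theta\colon V\to V'$ and a 2-form $\omega$ on $V$ relate $(v,\iota_v\omega+\Theta^*\alpha')\in\VV$ to $(\Theta v,\alpha')\in\VV'$. Given Lagrangian sub-bundles $E,E'$, the pair is a \emph{strong Dirac morphism}
\[(\Theta,\omega)\colon(\VV,E)\da(\VV',E')\]
if, fiberwise, each element of $E'$ is related to a unique element of $E$. Such morphisms can be composed. The zero morphism $(\VV,E)\da(0,0)$ is strong exactly when $E\cap V=0$, and $(0,\omega)\colon(\VV,V)\da(0,0)$ is strong exactly when $\omega$ is non-degenerate.

\subsection{Groupoids and Hamiltonian spaces}
A \emph{quasi-symplectic groupoid} is a Lie groupoid $\G\rra X$ with a multiplicative 2-form $\omega$ and a closed 3-form $\eta$ on $X$, such that
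\[ d\omega=s^*\eta-t^*\eta,\qquad \dim\G=2\dim X,\qquad \ker\omega\cap\ker ds\cap\ker dt=0.\]
The anchor and contraction with $\omega$ identify the Lie algebroid of $\G$ with an $\eta$-twisted Dirac structure $E\subset\T X$ \cite{BCWZ}. We call $E$ \emph{regular} if its projection to $TX$ has constant rank, and \emph{of compact type} if it arises from a compact groupoid.

A \emph{Hamiltonian space} is a $\G$-space $\Phi\colon M\to X$ with a 2-form $\omega_M$ such that
\begin{enumerate}
\item[(i)] $d\omega_M=-\Phi^*\eta$,
\item[(ii)] the action $\G\times_XM\to M$ pulls $\omega_M$ back to $\omega+\omega_M$,
\item[(iii)] $\ker\omega_M\cap\ker d\Phi=0$.
\end{enumerate}
In this case $(d\Phi,\omega_M)\colon(\T M,TM)\da(\T X,E)$ is a strong Dirac morphism \cite{BC,Xu}.

\begin{examples}\label{ex:basic}
(a) For a compact Lie group $K$, the groupoid $T^*K=K\ltimes\kk^*$ carries its canonical symplectic form, with $\eta=0$.

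(b) Let $G$ be compact and connected, let $\kappa$ be an automorphism of finite order, and fix an inner product on the Lie algebra invariant under $G\rtimes\la\kappa\ra$. The conjugation groupoid of $G\rtimes\la\kappa\ra$ is quasi-symplectic \cite{AMM,Xu}, and hence so is its open subgroupoid $G\ltimes G\kappa$. The Hamiltonian spaces are the \emph{twisted q-Hamiltonian spaces} of \cite{BY,Kn2,Me}. If $Z$ is a finite central subgroup fixed pointwise by $\kappa$, the structure descends to $(G/Z)\ltimes G\kappa$.
\end{examples}

\subsection{Morita equivalences}
A \emph{Morita equivalence} from $\G$ to $\G'$ is a principal bibundle $P$ with a 2-form making it a Hamiltonian space for $\G\times\overline{\G'}$, where the bar reverses the signs of the forms \cite{Xu}. A \emph{2-isomorphism} is an isomorphism of bibundles preserving the 2-forms. Condition (iii) is automatic here. Indeed, a vector in the kernel of the projection to $X'$ is generated by an element of $E$. If it is also killed by $\omega_P$ and by the submersion to $X$, then both components of this element vanish.

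For gluing it is convenient to use the stack $\X=[X/\G]$. The pair $(\omega,\eta)$ defines a torsor on $\X$ under the sheaf of closed 2-forms. Its sections over $f\colon S\to X$ are the 2-forms $\beta$ with $d\beta=-f^*\eta$, and an arrow $\gamma\colon S\to\G$ acts by $\beta\mapsto\beta+\gamma^*\omega$. Conditions (i) and (ii) say that a Morita equivalence is an equivalence of stacks together with an isomorphism of these torsors. We refer to $\X$ with its torsor as a \emph{quasi-symplectic stack}, and write $|\X|$ for the orbit space. Since stacks and torsors satisfy descent, quasi-symplectic stacks, equivalences and 2-isomorphisms can be glued from local data.

\subsection{Local models}
The following normal form is our starting point.

\begin{theorem}[Zung {\cite[Section 2.1]{Zu}}]\label{th:zung}
Let $\G$ be a proper quasi-symplectic groupoid, and $K$ the isotropy group of $x\in X$. The restriction of $\G$ to some saturated neighborhood of $x$ is Morita equivalent to the restriction of $T^*K$ to an invariant neighborhood of $0\in\kk^*$, with $x$ corresponding to $0$.
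\end{theorem}

\begin{proposition}\label{prop:germ}
Let $K,K'$ be compact and connected. Any germ of a Morita equivalence between $T^*K$ and $T^*K'$, taking the orbit $0$ to the orbit $0$, is 2-isomorphic to the germ induced by an isomorphism $K\to K'$.
\end{proposition}
\begin{proof}
The bibundle $P$ is a symplectic manifold with a Hamiltonian $K\times K'$-action. The zero level $O$ of its moment map is a free orbit of $K$ and also of $K'$, so a base point in $O$ defines an isomorphism $\phi\colon K\to K'$. The orbit $O$ is isotropic and has half the dimension of $P$. The equivariant Lagrangian neighborhood theorem identifies a neighborhood of $O$ with a neighborhood of the zero section in $T^*O$. The moment maps agree, since both vanish on $O$. The projections of $P$ are proper, so this identifies the germs of bibundles. Finally, $T^*O$ is the bibundle defined by $\phi$.
\end{proof}

Let $K$ be connected, with maximal torus $T$ and closed chamber $\tf^*_+$. We will use two standard equivalences. First, translation by an element of $(\kk^*)^K$ is an automorphism of the symplectic groupoid $T^*K$. Second, let $L\supset T$ be the connected subgroup defined by a set of simple roots, and let $V\subset\tf^*_+$ be an open set meeting only the walls of these roots. Then $L\cdot V$ is open in $\mathfrak l^*$, and $K\cdot V=K\times_L(L\cdot V)$. The inclusion of the \emph{cross-section}
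\begin{equation}\label{eq:cross}
L\ltimes(L\cdot V)\hookrightarrow K\ltimes(K\cdot V)
\end{equation}
preserves the 2-forms, and hence is a Morita equivalence.

\section{Root orbifolds}\label{sec:root}
\subsection{Definition}
The chamber $\tf^*_+$ of a compact connected group is a manifold with corners, whose cotangent spaces contain the lattice $\Lambda=\ker(\exp)\subset\tf$. We normalize the roots to lie in $\Lambda^*=\on{Hom}(\Lambda,\Z)$. Along the $i$-th wall we have a function and a constant vector field,
\[ t_i=\la\,\cdot\,,\alpha_i^\vee\ra,\qquad \alpha_i,\]
given by the simple coroot and the simple root.

\begin{definition}
A \emph{root manifold} is a manifold with corners $B$, with a bundle of lattices $\Lambda\subset T^*B$ and, along each local facet, the germs of a function $t_i$ and a vector field $\alpha_i$, such that these data are locally isomorphic to those of a chamber. A \emph{root orbifold} is an orbifold with corners, not necessarily effective, whose charts are root manifolds and whose changes of charts preserve the data.
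\end{definition}

The lattice defines an integral affine structure. We call a function \emph{integral affine} if its differential lies in $\Lambda$. The $t_i$ are integral affine, and the $\alpha_i$ are parallel. At each $b\in B$, the lattice $\Lambda_b$ and the pairs $(\alpha_i,dt_i)$ of the facets through $b$ form a based root datum.

\subsection{The orbit space}
\begin{proposition}\label{prop:orbit}
A proper quasi-symplectic stack $\X$ canonically determines a root orbifold $\B$ with underlying space $|\X|$, and a map $\X\to\B$. For each chart $V\to\B$, the pull-back $\X_V$ has connected isotropy groups and orbit space $V$.
\end{proposition}
\begin{proof}
Suppose first that all isotropy groups are connected. Theorem \ref{th:zung} gives charts on $|\X|$ with values in chambers. Using \eqref{eq:cross} and a translation, such a chart can be re-centered at any of its points. By Proposition \ref{prop:germ}, two charts centered at the same point differ by an isomorphism of based root data. Hence $|\X|$ is a root manifold.

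In general, consider representable \'etale maps $\Y\to\X$, where $\Y$ is proper with connected isotropy groups. These cover $\X$, since in Theorem \ref{th:zung} one may pass from $K$ to its identity component $K^0$. They are closed under fiber products.

A representable \'etale map between two such stacks is locally an open embedding. Indeed, over a local model $[U/K^0]$ it is given by an equivariant local diffeomorphism to $U$, and every point over $0$ is fixed by the connected group $K^0$. Consequently, for a cover $\Y\to\X$ the orbit spaces form an \'etale groupoid of root manifolds
\[ |\Y\times_\X\Y|\rra|\Y|,\]
whose Morita class does not depend on the cover. For $\X=[U/K]$ it is the action groupoid of the finite group $K/K^0$ on $U/K^0$. It thus defines a root orbifold $\B$, and $\Y$ is the pull-back of $\X$ to $|\Y|$.
\end{proof}

A proper quasi-symplectic stack, together with an identification of its root orbifold with $\B$, will be called a \emph{realization} of $\B$. By descent, this amounts to a compatible family of realizations of the charts of $\B$.

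\subsection{The split realization}\label{subsec:split}
Recall that a based root datum determines a \emph{pinned} compact connected group, that is, a group with a maximal torus, a chamber, and a homomorphism from $\on{SU}(2)$ for each simple root. It is unique up to a unique pinned isomorphism.

Call a connected open subset $V$ of a root manifold \emph{small} if it is isomorphic to an open subset of a chamber. Let $K_V$ be the pinned group whose lattice is $\Gamma(V,\Lambda)$, and whose simple roots are those of the walls meeting $V$. Then $V$ embeds as an open subset of the chamber of $K_V$, canonically up to a translation by $(\kk_V^*)^{K_V}$. Hence the symplectic groupoid
\[ K_V\ltimes(K_V\cdot V)\]
depends only on $V$. For a connected open subset $V'\subset V$, the pinnings give a canonical inclusion $K_{V'}\subset K_V$, and \eqref{eq:cross} gives an inclusion of groupoids which is an equivalence over $V'$. These inclusions are strictly compatible with composition, and with isomorphisms of root manifolds. They therefore glue to a realization $\X^0$ of any root orbifold $\B$. We call it the \emph{split realization}.

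\section{The classification}\label{sec:class}
\subsection{The sheaf $\ZZ$}
Let $\ZZ$ be the sheaf on $\B$ of 2-automorphisms of the identity equivalence of $\X^0$. Over a small set $V$, its sections are the smooth maps $z\colon K_V\cdot V\to K_V$ such that
\[ z(\xi)\cdot\xi=\xi,\qquad z(k\cdot\xi)=kz(\xi)k^{-1},\]
and such that the graph of $z$ is Lagrangian in $T^*K_V$. Such a map is determined by its restriction to $V$, which takes values in the maximal torus. Thus $\ZZ$ is a sheaf of abelian groups, consisting of certain sections of $T^*V/\Lambda$.

To describe these sections, let $\on{Aff}$ be the locally constant sheaf of integral affine functions, and $\Co$ the sheaf of functions coming from smooth invariant functions on $K_V\cdot V$. Let $\wt\Co$ be the sheaf of functions that have the form $f+\ell$ near each point $b$, where $f\in\Co$, and $\ell$ is affine with $\la d\ell,\alpha_i\ra\in\Z$ for the facets through $b$.

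\begin{proposition}\label{prop:sheaf}
There are exact sequences of sheaves
\[ 0\to\on{Aff}\to\wt\Co\xrightarrow{\ \exp\circ\, d\ }\ZZ\to0,\qquad
0\to\Co\to\wt\Co\to\bigoplus_i\Z_{F_i}\to0.\]
The sum is over the local facets $F_i$, and the last map is the derivative in the direction $\alpha_i$ along $F_i$.
\end{proposition}
\begin{proof}
It suffices to consider stalks at $0\in\kk^*$. Let $z$ be a germ in $\ZZ$. By equivariance $z(0)$ is central, so $z(0)=\exp\zeta$ with $\zeta\in\tf$ and $\la\zeta,\alpha_i\ra\in\Z$. Write $z=z(0)\exp\nu$, where $\nu\colon\kk^*\to\kk$ is an equivariant germ with $\nu(0)=0$. Since $\nu(\xi)$ stabilizes $\xi$, the canonical 1-form pulls back to $\la\xi,z^{-1}dz\ra=\la\xi,d\nu\ra$. Thus the graph of $z$ is Lagrangian exactly when $\nu$, viewed as a 1-form on $\kk^*$, is closed. This means $\nu=df$ with $f$ invariant, and on the chamber we get $z=\exp d(f+\ell)$ with $d\ell=\zeta$. Conversely, every pair $f,\ell$ gives a germ $\exp(d\ell)\exp(df)$ in $\ZZ$. It is trivial exactly when $d(f+\ell)\in\Lambda$. This proves the first sequence.

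For the second, the derivative of $f\in\Co$ in the direction $\alpha_i$ vanishes along $F_i$, by reflection invariance. So $f+\ell$ maps to the integers $\la d\ell,\alpha_i\ra$. These can be prescribed arbitrarily, since the simple roots are independent. They all vanish exactly when $\ell\in\Co$.
\end{proof}

\subsection{The classification theorem}
\begin{theorem}[Classification]\label{th:class}
For every root orbifold $\B$, the equivalence classes of realizations of $\B$ are in canonical bijection with $H^2(\B,\ZZ)$, with the split realization corresponding to $0$. Hence the Morita classes of proper quasi-symplectic groupoids are in bijection with the isomorphism classes of pairs $(\B,c)$, where $\B$ is a root orbifold and $c\in H^2(\B,\ZZ)$.
\end{theorem}
\begin{proof}
Let $\X$ be a realization. To a chart $V\to\B$, assign the groupoid whose objects are the equivalences $\X^0_V\to\X_V$ inducing the identity on $V$, and whose arrows are the 2-isomorphisms. This defines a stack over $\B$. We claim that it is a gerbe with band $\ZZ$.

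Near $b\in V$, the stack $\X_V$ is equivalent to a neighborhood of $0$ in $[\kk^*/K]$, for a connected group $K$ with the based root datum of $b$. Choosing a pinning of $K$ gives a local object. Two local objects differ by a germ of a self-equivalence of $T^*K$ inducing the identity on the chamber. By Proposition \ref{prop:germ}, this germ comes from an automorphism of $K$. That automorphism acts trivially on the based root datum, so it is inner, and the germ is 2-isomorphic to the identity. Finally, composition identifies the automorphism sheaf of any object with $\ZZ$. This proves the claim. Let $c(\X)\in H^2(\B,\ZZ)$ be the class of the gerbe \cite{Gi}.

Concretely, choose objects $\phi_a$ over charts $V_a$ covering $\B$, and 2-isomorphisms $u_{ab}$ between them over a cover of the overlaps. Then $c(\X)$ is represented by the cocycle $z_{abc}=u_{ab}u_{bc}u_{ac}^{-1}$. The data $\phi_a,u_{ab}$ identify $\X$ with the stack obtained by re-gluing the pieces $\X^0_{V_a}$, using the identity equivalences on overlaps and the 2-isomorphisms $z_{abc}$ on triple overlaps. Cohomologous cocycles give equivalent results, so $c(\X)$ determines $\X$.

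Conversely, the coherence condition for such a re-gluing is the cocycle identity, so it can be carried out for any cocycle. The resulting stack lies over the Hausdorff space underlying $\B$, and locally has a finite cover by $[K_V\cdot V/K_V]$. It is therefore a proper quasi-symplectic stack, and it realizes the given class. The last assertion follows from Proposition \ref{prop:orbit}.
\end{proof}

\subsection{Convex root manifolds}
A root manifold is \emph{convex} if it is affinely isomorphic to a convex subset of $\R^n$. The following vanishing result is a counterpart of one in \cite{Kn2}.

\begin{corollary}\label{cor:convex}
Every realization of a convex root manifold $B$ is split.
\end{corollary}
\begin{proof}
The sheaf $\Co$ is fine, and the facets of $B$ are convex. The second sequence in Proposition \ref{prop:sheaf} thus gives $H^2(B,\wt\Co)=0$. Since $B$ is contractible, $H^3(B,\on{Aff})=0$. The first sequence now gives $H^2(B,\ZZ)=0$.
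\end{proof}

\begin{example}
Take an integral realization of any generalized Cartan matrix, with linearly independent coroots. Let $B$ be the set of points in the fundamental chamber at which the vanishing simple coroots form a subset of finite type. This is a convex root manifold, so it determines a unique proper moment map theory.
\end{example}

\section{Locally polyhedral affine spaces}\label{sec:poly}
This Section contains the geometric input for all of our remaining results.

Let $Q$ be a connected metric space and $D\colon Q\to\R^n$ a continuous map. A \emph{cell} is a subset of $Q$ that $D$ maps homeomorphically onto an $n$-dimensional compact convex polytope with rational facet normals. We identify a cell with its image. We make two assumptions:
\begin{enumerate}
\item[(a)] Every point of $Q$ has a neighborhood which is a cell.
\item[(b)] A group $\Pi$ acts on $Q$ by isometries, with compact quotient, and $D$ is equivariant for a homomorphism $\Pi\to\on{GL}(n,\Z)\ltimes\R^n$.
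\end{enumerate}

\begin{theorem}\label{th:poly}
There are a rational subspace $W\subset\R^n$ and a compact convex polytope $\Delta\subset\R^n/W$, both $\Pi$-invariant, with the following properties.
\begin{enumerate}
\item[(i)] $D$ is a local homeomorphism from $Q$ to the pre-image of $\Delta$ in $\R^n$.
\item[(ii)] A subgroup $\Pi'\subset\Pi$ of finite index acts trivially on $\R^n/W$.
\item[(iii)] The induced map $Q/\Pi'\to\Delta$ is onto.
\end{enumerate}
\end{theorem}

We regard affine functions on $\R^n$ as functions on $Q$, and call them \emph{integral} if their linear part is integral. Fix finitely many cells whose interiors in $Q$ have $\Pi$-translates covering $Q$. These translates will be called \emph{standard cells}.

\subsection{Sublevel sets}
\begin{lemma}\label{lem:sublevel}
For any integral affine function $t$, the subset $\{t\le0\}\subset Q$ is path connected or empty.
\end{lemma}
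\begin{proof}
By (b) there is $\delta>0$ such that every ball of radius $\delta$ lies in a standard cell. We first find $\epsilon>0$, independent of $t$, with the following property:
\begin{quote}
$(*)$ For every standard cell $R$ and $x\in R$ there is $y\in R$, at distance less than $\delta$ from $x$, such that $t(y)\le t(x)-\epsilon$ or $t(y)=\min_Rt$.
\end{quote}
Since $\Pi$ preserves the metric and the set of integral functions, it suffices to treat a single cell $R$. Its edges have rational directions. Hence there is $c>0$ such that the change of any integral function along an edge is either zero or at least $c$ in absolute value. A vertex that does not minimize $t$ has an edge along which $t$ decreases, so its value is at least $\min_Rt+c$.

Choose $\theta>0$ so small that moving total weight at most $\theta$ between vertices, in any convex combination, displaces the point by less than $\delta$. Write $x$ as a convex combination of vertices. Move weight $\theta$ from the non-minimizing vertices to a minimizing one, or all of their weight if it is less than $\theta$. The resulting point satisfies $(*)$ with $\epsilon=c\theta$.

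Now suppose that two points of $\{t\le a\}$ are joined by a path in $\{t\le a+\epsilon\}$. We claim that they are joined in $\{t\le a\}$. Choose points $x_0,\ldots,x_p$ along the path, from one end point to the other, with successive distances less than $\delta$. We construct points $y_j$ within distance $\delta$ of $x_j$ such that $t(y_j)\le a$, starting with $y_0=x_0$.

Given $y_j$, let $R$ be a standard cell containing the $\delta$-ball around $x_j$. It contains $y_j$ and $x_{j+1}$. Let $y_{j+1}\in R$ be the point obtained from $x_{j+1}$ by $(*)$. In the first case of $(*)$ we have $t(y_{j+1})\le a$. In the second case, $t(y_{j+1})\le t(y_j)\le a$. The segment from $y_j$ to $y_{j+1}$ in $R$ lies in $\{t\le a\}$, and a last segment joins $y_p$ to $x_p$. This proves the claim.

Any two points of $\{t\le0\}$ are joined by a path in $\{t\le N\epsilon\}$ for some integer $N$. Apply the claim $N$ times.
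\end{proof}

An affine function $t$ with primitive integral linear part is a \emph{wall at $q\in Q$} if $t(q)=0$, and $t\ge0$ is a facet inequality of a cell which is a neighborhood of $q$. This does not depend on the cell, since any two such cells agree near $q$. Let $\mathcal T$ be the set of all walls.

\begin{corollary}\label{cor:walls}
Every $t\in\mathcal T$ is non-negative on $Q$, and is a wall at each of its zeros.
\end{corollary}
\begin{proof}
The set of points at which $t$ is a wall is non-empty, and is both open and closed in $\{t\le0\}$. By Lemma \ref{lem:sublevel} it is all of $\{t\le0\}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:poly}}
Let $W$ be the common kernel of the linear parts of the walls. It is a rational subspace. Put
\[ \Delta=\{x\in\R^n/W\,|\ t(x)\ge0\text{ for all }t\in\mathcal T\}.\]
This is a closed convex $\Pi$-invariant set, and by Corollary \ref{cor:walls} it contains the image of $Q$. At the points of $Q$ without walls, $D$ is an open map to $\R^n$. Such points exist, and they map to the interior of $\Delta$.

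We show that $\Delta$ is bounded, assuming as we may that $\mathcal T\neq\emptyset$. Consider the characteristic function of Koszul and Vinberg,
\[ \varphi(x)=\int_{(\R^n/W)^*}e^{m(\xi)-\xi(x)}\,d\xi\ \in(0,\infty],\qquad m(\xi)=\inf_\Delta\xi.\]
The convex cone $C=\{m>-\infty\}$ contains the linear parts of all walls, so it has non-empty interior. The function $\varphi$ has the following properties.
\begin{itemize}
\item It is $\Pi$-invariant, since the linear action on $\R^n/W$ preserves a lattice and hence the volume.
\item It is lower semicontinuous, by Fatou's lemma.
\item It is finite at interior points of $\Delta$, where the integrand decays exponentially.
\item It is infinite at any $x\in\Delta$ where a wall $t$ vanishes, since there the integrand is non-decreasing along the rays $\xi+s\,dt$, $s\ge0$.
\end{itemize}
Since $Q/\Pi$ is compact, the pull-back of $\varphi$ to $Q$ attains a finite minimum, necessarily at a point without walls. The image $x$ of this point is a local minimum of $\varphi$. If $\Delta$ were unbounded, it would contain a ray in some direction $v\ne0$. Then $\xi(v)\ge0$ on $C$, with strict inequality almost everywhere, and so $\varphi(x+sv)<\varphi(x)$ for $s>0$. This is a contradiction.

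The image of $\Pi$ in the affine group of $\R^n/W$ preserves the compact convex body $\Delta$, and its linear parts preserve a lattice. It is therefore finite, which proves (ii). Every wall defines a facet of a standard cell, so $\mathcal T$ has finitely many $\Pi$-orbits. By (ii) it is a finite set, and $\Delta$ is a polytope.

By Corollary \ref{cor:walls}, the walls vanishing at $q$ are exactly the facet inequalities active at $q$ for a cell around $q$. Hence this cell agrees near $D(q)$ with the pre-image of $\Delta$, proving (i). Finally, the image of $Q/\Pi'$ in $\Delta$ is compact, and it is open by (i). This gives (iii). \qed

\section{Compact orbit spaces}\label{sec:compact}
\subsection{The holonomy cover}\label{subsec:hol}
Let $\B$ be a connected root orbifold of dimension $n$. The germs of coordinate systems identifying $\Lambda$ with $\Z^n$ form a covering of $\B$, principal for the discrete group $\on{GL}(n,\Z)\ltimes\R^n$. Choose a connected component, with stabilizer $\Pi$, and call it the \emph{holonomy cover}. Its local groups act trivially on the charts, so its underlying space is a root manifold $\wt B$. Evaluation of germs gives a $\Pi$-equivariant \emph{developing map} $D\colon\wt B\to\R^n$. A Riemannian metric on $\B$ gives a $\Pi$-invariant metric on $\wt B$.

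\subsection{The splitting theorem}
Let $(a_{ij})_{i,j\in J}$ be an indecomposable generalized Cartan matrix of affine type. Its dual labels $a_i^\vee$ are the coprime positive integers with $\sum_ia_i^\vee a_{ij}=0$ \cite{Ka}. Its \emph{alcove at level $k>0$} is the simplex
\[ \Big\{(t_i)_{i\in J}\ \Big|\ t_i\ge0,\ \ \sum_i a_i^\vee t_i=k\Big\}.\]

\begin{theorem}[Splitting]\label{th:split}
Every compact connected root orbifold has a finite cover $\B'$ with an affine isomorphism
\[ \B'\cong\Delta_1\times\cdots\times\Delta_m\times\B_0,\qquad m\ge0,\]
where $\B_0$ is a compact connected integral affine orbifold without boundary. The functions $t_i$ and the parallel vector fields $\alpha_i$ of the facets extend over all of $\B'$. The matrix $a_{ij}=\la dt_i,\alpha_j\ra$ is a direct sum of $m$ indecomposable generalized Cartan matrices of affine type, and the $t_i$ identify $\Delta_s$ with the alcove of the $s$-th summand, at some level $k_s>0$.
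\end{theorem}
\begin{proof}
Apply Theorem \ref{th:poly} to $Q=\wt B$, and let $\B'$ be the finite cover defined by $\Pi'$. We obtain a surjection $\B'\to\Delta$ which in charts is the projection along $W$. Since $\wt B$ is a manifold with corners, the polytope $\Delta$ is simple. Choose a connection for this projection. As $\B'$ is compact, parallel transport along the segments from an interior point gives a diffeomorphism $\B'\cong\Delta\times\B_0$. The fiber $\B_0$ is compact, connected and without boundary. It is integral affine because $W$ is rational.

Let $F_1,\ldots,F_N$ be the facets of $\Delta$, so that the $F_i\times\B_0$ are those of $\B'$. Each $t_i$ is a positive multiple of a wall, hence it is a global affine function, pulled back from $\Delta$. Each $\alpha_i$ is a section of the local system $\Lambda^*$ over $F_i\times\B_0$. It extends uniquely over $\B'$, since $F_i$ and $\Delta$ are contractible. Thus the $a_{ij}$ are integers, with $a_{ii}=2$. For a vertex $v$ of $\Delta$, let $I(v)$ be the set of facets through $v$. The submatrix indexed by $I(v)$ is a Cartan matrix of finite type.

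We claim that
\begin{equation}\label{eq:neg}
a_{ij}<0\quad\text{ if }F_i\cap F_j=\emptyset.
\end{equation}
Let $v$ be a vertex at which $t_i|_{F_j}$ is minimal, and write $dt_i=\sum_{l\in I(v)}m_l\,dt_l$. By minimality, $m_l\ge0$ for $l\ne j$. If also $m_j\ge0$, then $v$ would minimize $t_i$ on $\Delta$. This is impossible, since $t_i(v)>0$. Hence $m_j<0$, and
\[ a_{ij}=2m_j+\sum_{l\in I(v),\,l\neq j}m_la_{lj}<0.\]
This proves \eqref{eq:neg}. Two facets that meet share a vertex, so $A=(a_{ij})$ is a generalized Cartan matrix.

Since $\Delta$ is bounded, there is a relation $\sum_ic_i\,dt_i=0$ with all $c_i>0$. It gives $\sum_ic_ia_{ij}=0$ for all $j$. An indecomposable generalized Cartan matrix with a positive null vector is of affine type, as is its transpose, and it has corank one \cite[Theorem 4.3, Corollary 4.3]{Ka}. So $A$ is a direct sum of affine blocks, indexed by sets $J_1,\ldots,J_m$. No $I(v)$ contains a whole block. Therefore
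\[ N-m=\on{rank}A\le\dim\Delta=|I(v)|\le N-m.\]
It follows that the space of linear relations among the $dt_i$ has dimension $m$, and so it coincides with the left null space of $A$. Thus the functions $k_s=\sum_{i\in J_s}a_i^\vee t_i$ are positive constants, and these are the only relations. Hence $\Delta$ is the product of the alcoves.

Finally, fix a vertex $v$. The matrix indexed by $I(v)$ is invertible, so the $\alpha_i$ with $i\in I(v)$ span a parallel complement to the fibers of $\B'\to\Delta$. For this choice of connection, the trivialization is affine.
\end{proof}

\begin{remark}
The splitting need not respect the lattice or the roots. Take $B=[0,k]\times\R/\Z$, with coordinates $x,y$ and $\Lambda=\Z\,dx\oplus\Z\,dy$. For $p\in\Z$ put
\[ t_1=x,\quad t_0=k-x,\qquad \alpha_1=2\partial_x,\quad\alpha_0=-2\partial_x+p\,\partial_y.\]
For $p=0$ this is the root manifold of $\on{SU}(2)\times\on{U}(1)$-valued moment maps. For $p\ne0$ the two roots are linearly independent, as they are for a loop group extended by the rotation circle. The resulting theories are not equivalent to a product of the $\on{SU}(2)$-valued theory with a regular one.
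\end{remark}

\subsection{Group-valued moment maps}
Let $G$ be compact, simple and simply connected, of type $X_l$, and let $\kappa$ be a diagram automorphism of order $r\in\{1,2,3\}$. We recall the structure of $G\ltimes G\kappa$; see \cite{Kn2,Me} and \cite[Chapter 8]{Ka}. The orbits are parametrized by an alcove in $\tf^\kappa$. The stabilizers are connected, with maximal torus $T^\kappa$. Their simple roots are the linear parts of those simple roots of the affine algebra $X_l^{(r)}$ that vanish at the given point. The exponential map and the inner product identify slices with the models of Theorem \ref{th:zung}.

The root orbifold of $G\ltimes G\kappa$ is thus an alcove with Cartan matrix $X_l^{(r)}$. Its lattice is spanned by the coroots $dt_i$, because one of the vertex stabilizers is simply connected. (This is $G^\kappa$, except for $A_{2n}^{(2)}$, where it is $\on{Sp}(n)$.) Every indecomposable affine Cartan matrix occurs in this way \cite[Theorem 4.8]{Ka}. Rescaling the inner product rescales the $t_i$, so every level $k>0$ occurs as well.

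\begin{theorem}\label{th:sc}
Let $\G\rra X$ be a proper, source connected quasi-symplectic groupoid, with compact orbit space and with $X$ connected and simply connected. Then $\G$ is Morita equivalent to
\[ (G/Z)\ltimes G\kappa,\]
where $G$ is a compact simply connected group with an invariant inner product, $\kappa$ is a product of diagram automorphisms of its simple factors, and $Z$ is a central subgroup fixed pointwise by $\kappa$. In particular, the category of Hamiltonian $\G$-spaces is equivalent to that of twisted q-Hamiltonian $G$-spaces on which $Z$ acts trivially.
\end{theorem}
\begin{proof}
A covering of the root orbifold $\B$ pulls back to a covering of $X$ with a $\G$-action. The latter is a union of copies of $X$, and each copy is invariant since $\G$ is source connected. Hence $\B$ has no non-trivial connected covering. In particular $\B'=\B$, and $\wt B$ is compact. Its image under $D$ is compact, and open in the pre-image of $\Delta$, so $W=0$. Thus $\B_0$ is the quotient of a point by a finite group. This group is trivial, again because there are no coverings.

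We conclude that $\B=\Delta_1\times\cdots\times\Delta_m$. Choose $G$, $\kappa$ and the inner product, one simple factor for each $\Delta_s$, to match the Cartan matrices and the levels. The root orbifold of $G\ltimes G\kappa$ then agrees with $\B$, except that its lattice is the span $\Lambda_0\subset\Lambda$ of the coroots.

Put $Z=\Lambda/\Lambda_0\subset T^\kappa$. The weights of $T^\kappa$ on the Lie algebra of $G$ are integer combinations of the $\alpha_i$, and these are integral on $\Lambda$. Hence $Z$ is central in $G$. The groupoid $(G/Z)\ltimes G\kappa$ has lattice $\Lambda$, so it is a realization of $\B$. By Corollary \ref{cor:convex}, any two realizations are equivalent. The statement about Hamiltonian spaces follows from \cite{Xu}.
\end{proof}

\section{The Dixmier-Douady class}\label{sec:dd}
\subsection{The bundle $\A_E$}
We recall from \cite[Sections 3.5 and 5]{AM} the properties of the Dixmier-Douady bundle $\A_E$ of a Dirac structure $(\VV,E)$. They hold equivariantly for compact groups.
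\begin{enumerate}
\item[(a)] A strong Dirac morphism induces a Morita morphism $\A_E\da\A_{E'}$, compatibly with composition up to 2-isomorphism.
\item[(b)] $\A_V$ is canonically Morita isomorphic to the stabilized Clifford bundle $\Cl(V)$. The square $\Cl(V)^{\otimes2}$ is canonically Morita trivial.
\item[(c)] For a symplectic form $\omega$ on $V$, the morphism $(0,\omega)\colon(\VV,V)\da(0,0)$ induces the $\on{Spin}_c$-structure defined by $\omega$.
\end{enumerate}
The construction is compatible with direct sums. We write $\on{DD}(\A_E)$ for the component of the Dixmier-Douady class in $H^3(\,\cdot\,,\Z)$.

\subsection{Local trivializations}
Let $\X=[X/\G]$ be a proper quasi-symplectic stack. Suppose we are given a small chart $V\to\B$, together with an equivalence of $\X_V$ with $[K\cdot V/K]$, where $K=K_V$. Put $X_V=X\times_\X\X_V$. This manifold is \'etale over $X$, and inherits the Dirac structure $E$. The bibundle of the equivalence is a principal $K$-bundle $\pi\colon P\to X_V$, with a 2-form $\omega_P$ and a moment map $\mu\colon P\to\kk^*$.

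The Dirac structure of $\kk^*$ is transverse to $T\kk^*$. Composing the morphism for $(\pi,\mu)$ with the zero morphism on the second factor, we obtain a $K$-equivariant strong Dirac morphism
\begin{equation}\label{eq:P}
(d\pi,\omega_P)\colon(\T P,TP)\da(\T X_V,E).
\end{equation}
By (a) and (b), it gives an equivariant Morita trivialization of $\pi^*\A_E^{\otimes2}$. This descends to a Morita trivialization $\mathcal S_K$ of $\A_E^{\otimes 2}$ over $X_V$.

Over the interior of $V$ we may instead use the cross-section \eqref{eq:cross} for $L=T$. It gives a principal $T$-bundle $P'\subset P$, and a trivialization $\mathcal S_T$. Let $\rho$ be the half-sum of the positive roots of $K$.

\begin{lemma}\label{lem:rho}
Over the interior of $V$, the trivializations $\mathcal S_K$ and $\mathcal S_T$ differ by the line bundle associated to $P'$ with weight $\pm2\rho$. The sign is universal.
\end{lemma}
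\begin{proof}
We have $TP|_{P'}=TP'\oplus\kk/\tf$, where the second summand is embedded by the action of the root spaces. The map $d\pi$ vanishes on this summand. By the moment map condition, the two summands are $\omega_P$-orthogonal, and the restriction $\sigma$ of $\omega_P$ to $\kk/\tf$ is, up to a universal sign, the Kirillov form at the regular dominant element $\mu$. Along $P'$, the morphism \eqref{eq:P} therefore factors as
\[ (\T P,TP)|_{P'}\overset{(\on{pr},\sigma)}{\da}(\T P',TP')\da(\T X_V,E).\]
By (c), the first arrow contributes the $\on{Spin}_c$-structure of $(\kk/\tf,\sigma)$. After squaring, this contributes the canonical line of $\kk/\tf$, which has weight $\pm2\rho$. The Lemma follows from (a).
\end{proof}

\subsection{The regularity criterion}
\begin{theorem}\label{th:dd}
Let $(\G\rra X,\omega,\eta)$ be a compact quasi-symplectic groupoid over a connected manifold, with Dirac structure $E$. If $E$ is regular, then $2\on{DD}(\A_E)=0$. If $E$ is not regular, then $\on{DD}(\A_E)$ and $[\eta]$ are both non-zero in $H^3(X,\R)$.
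\end{theorem}
\begin{proof}
If $E$ is regular, let $U\subset TX$ be its projection. The inclusion and the leafwise 2-form give a strong Dirac morphism $(\mathbb U,U)\da(\T X,E)$. Hence $\on{DD}(\A_E)$ is the third integral Stiefel-Whitney class of $U$, which is 2-torsion.

Suppose $E$ is not regular. Then the dimension of the isotropy groups is not constant, so $\B$ has non-empty boundary and $m\ge1$ in Theorem \ref{th:split}. Let $O\to\B_0$ be a convex chart. By Corollary \ref{cor:convex}, we may identify the pull-back of $\X$ to $\Delta\times O$ with the split realization. Choose a block $J$, of level $k$, and a node $j\in J$. In $\Delta\times O$ put
\[ V_+=\{t_i>0\text{ for }i\ne j\},\qquad V_-=\{t_i>0\text{ for }i\notin J\setminus\{j\}\}.\]
These sets are convex and small, and their intersection is the interior. The corresponding groups $K_\pm$ have a common maximal torus $T$, and simple roots indexed by $\{j\}$ and $J\setminus\{j\}$ respectively. Choose points $o_\pm\in V_\pm$ lying on all walls of $K_\pm$, and use them as origins. The element
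\[ \lambda=a_j^\vee\,dt_j=-\sum_{i\in J\setminus\{j\}}a_i^\vee\,dt_i\ \in\Lambda\]
lies in the coroot lattices of both groups. Writing $\rho_\pm$ for the half-sums of positive roots, we have
\begin{equation}\label{eq:periods}
\la o_--o_+,\lambda\ra=k,\qquad \la\rho_+-\rho_-,\lambda\ra=\sum_{i\in J}a_i^\vee=:\mathsf h^\vee.
\end{equation}

We use $\lambda$ to construct a map $f\colon S^3\to\X$. Cover $S^3$ by two open balls $S_\pm$, meeting in a collar of $S^2$. Over the collar, take the principal $T$-bundle with Chern class $\lambda$, and the constant map to a point $\xi\in V_+\cap V_-$. The associated $K_\pm$-bundle extends over $S_\pm$, since $\lambda$ vanishes in $\pi_1(K_\pm)$. The equivariant map $\mu_\pm$ to $K_\pm\cdot V_\pm$ extends as well, since this set is equivariantly star-shaped about $o_\pm$. This defines $f$.

The fiber product $Y=S^3\times_\X X$ comes with maps
\[ S^3\xleftarrow{\ p\ }Y\xrightarrow{\ g\ }X.\]
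Since $\G$ is compact, $p$ is a proper surjective submersion, hence a fiber bundle with compact fiber $F$. Let $u\in H^3(S^3,\Z)$ be a generator. We claim that in real cohomology,
\begin{equation}\label{eq:classes}
g^*[\eta]=\pm k\,p^*u,\qquad g^*\on{DD}(\A_E)=\pm\mathsf h^\vee\,p^*u.
\end{equation}

For the first equation, note that $[\eta]$ is, up to sign, the class in $H^1(X,\Omega^2_{\rm cl})=H^3(X,\R)$ of the torsor of $\X$ pulled back to $X$. It thus suffices to compute the class of this torsor on $S^3$. Choose connections $\theta_\pm$ over $S_\pm$ which extend a $T$-connection $\theta$ over the collar. Up to a common sign, the forms $d\la\mu_\pm,\theta_\pm\ra$ are sections of the torsor over $S_\pm$. On the $T$-bundle we have $\mu_\pm=\xi-o_\pm$, so the two sections differ by $\la o_--o_+,d\theta\ra$. By \eqref{eq:periods}, the integral of this form over $S^2$ is $\pm k$.

For the second equation, $g^*\A_E^{\otimes2}$ is trivialized over $p^{-1}(S_\pm)$ by $\mathcal S_{K_\pm}$. By Lemma \ref{lem:rho} and \eqref{eq:periods}, the two trivializations differ by the pull-back of a line bundle of degree $\pm2\mathsf h^\vee$ on $S^2$. The Mayer-Vietoris sequence gives $2g^*\on{DD}(\A_E)=\pm2\mathsf h^\vee p^*u$. This proves \eqref{eq:classes}.

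It remains to show $p^*u\ne0$, for which we use a classical argument (cf.\ \cite{Go}). The Wang sequence of $p$ contains a derivation $\partial$ of $H^\bullet(F,\R)$ of degree $-2$, and $p^*u=0$ holds exactly when $\partial w=1$ for some $w\in H^2(F,\R)$. In that case $\partial w^l=l\,w^{l-1}$, and by induction $w^l\ne0$ for all $l$. This is impossible for a compact manifold $F$.
\end{proof}

For the Cartan-Dirac structure of a simple, simply connected group, \eqref{eq:classes} agrees with the value $\on{DD}(\A_E)=\mathsf h^\vee$ in \cite{AM}.

\begin{corollary}
A Dirac structure of compact type on a connected manifold is regular if its 3-form is exact, or if it is homotopic as a Lagrangian sub-bundle to one transverse to $TX$. In particular, twisted Poisson structures of compact type are regular.
\end{corollary}
\begin{proof}
The class $\on{DD}(\A_E)$ is a homotopy invariant of $E$. It vanishes if $E\cap TX=0$, since the zero morphism is then strong.
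\end{proof}

\section{Hamiltonian spaces}\label{sec:ham}
Let $\G\rra X$ be any proper quasi-symplectic groupoid with connected orbit space, and $\Phi\colon M\to X$ a compact connected Hamiltonian space. The holonomy cover of Section \ref{subsec:hol} pulls back to a covering of $M$. Let $\wt M$ be one of its components. Composing with the developing map, we obtain the \emph{developed moment map}
\[ \wt\Phi\colon\wt M\to\wt B\to\R^n.\]

\begin{theorem}[Convexity]\label{th:convex}
There are an affine subspace $A\subset\R^n$ with rational direction, a rational subspace $W$ of this direction, and a compact convex polytope $\Delta\subset A/W$, such that $\wt\Phi$ is an open map to the pre-image of $\Delta$ in $A$. The induced map $\wt M\to\Delta$ is onto, and descends to a finite cover of $M$.
\end{theorem}
\begin{proof}
We use the following form of the non-abelian convexity theorem \cite{Kn1,LMTW,Sj}. Let $K$ be compact and connected, $V\subset\tf^*_+$ convex and open, and $N$ a connected Hamiltonian $K$-manifold whose moment map is a proper map to $K\cdot V$. Then the induced map $N\to V$ has connected fibers and is open onto its image. The image is convex, and is locally a polyhedron with rational directions.

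Pull the stack $[M/\G]$ back to the holonomy cover, and consider the map from its orbit space to $\wt B$. Let $Q'$ be the space of connected components of the fibers of this map. Over a sufficiently small convex set $V\subset\wt B$, Theorem \ref{th:zung} presents the pull-back as the quotient of a Hamiltonian $K_V$-manifold, proper over $K_V\cdot V$, by a finite extension of $K_V$ acting trivially on $V$. Hence the part of $Q'$ over $V$ is a disjoint union of convex, locally rational polyhedral subsets of $V$. Moreover, the map $\wt M\to Q'$ is open.

Let $Q$ be the component of $Q'$ containing the image of $\wt M$. The affine span of the developed local polyhedra is locally constant on $Q$, so it is a fixed subspace $A$. The stabilizer of $Q$ in $\Pi$ preserves $A$, the lattice in its direction, and the length metric pulled back from $\wt B$. It acts with compact quotient, because $Q'/\Pi$ is a quotient of $M$. Theorem \ref{th:poly}, applied to $Q\to A$, gives $W$ and $\Delta$, and shows that $\wt\Phi$ is open. By part (ii) of that Theorem, the map to $\Delta$ descends to a finite cover of $M$. Its image is then open and compact, so it equals $\Delta$.
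\end{proof}

\begin{remark}
If $\wt M$ is compact, then $W=0$ and the image of $\wt\Phi$ is a convex polytope, as in the known convexity theorems for $\kk^*$-valued moment maps and for simply connected groups $G$ (cf.\ \cite{Zu}). For circle-valued moment maps of non-Hamiltonian symplectic circle actions, $\Delta$ is a point and $W=\R$. For symplectic actions of compact groups, a convexity theorem of this kind was proved by Benoist \cite{Be}.
\end{remark}

\end{document}
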